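\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ls}{\lesssim_*}
\newcommand{\Di}{\Delta^{-1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Failure of damping near the Kolmogorov flow]{Failure of uniform inviscid damping near the Kolmogorov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that nonlinear inviscid damping, in its usual quantitative form, is false for the Kolmogorov flow of the 2D Euler equation. This includes the rectangular tori on which the flow is Lyapunov stable and linearly damped at the rate $t^{-2}$. In every non-analytic Gevrey class, and for every $\gamma>1$, the vertical velocity obeys no bound $C\|\omega_0\|\,t^{-\gamma}$ on any neighborhood of the flow. The two critical lines emit slowly decaying waves, whose beat is resonant in the interior and starts an echo cascade.
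\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A central problem for two dimensional ideal fluids is to decide when linear inviscid damping persists for the full Euler equation. It persists for small Gevrey perturbations of the Couette flow \cite{BM,IJ1,HIZ}, of a point vortex \cite{IJ2}, and of a class of monotone shear flows \cite{IJ3,MZ}. In all these theorems the mixing is non-degenerate wherever the vorticity varies. One would like to extend them to general stable shear flows and vortices, where the mixing degenerates somewhere, and the linear theory has been developed with this aim \cite{BCV,WZZ,IIJ,BCJ}. The nonlinear problem for non-monotone shear flows is listed as open in \cite{HIZ}.

In this paper we show that the extension is false for the basic example without boundary, the Kolmogorov flow.

\subsection{The main theorem}
Let $U(y)=\cos y$ and consider the flow $(U,0)$ on $(\R/\ell\Z)\times(\R/2\pi\Z)$. A perturbation $\omega$ of its vorticity satisfies
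\begin{equation}\label{euler}
\partial_t\omega+U\partial_x(\omega+\psi)+\{\psi,\omega\}=0,\qquad \Delta\psi=\omega,\qquad (u^x,u^y)=(-\partial_y\psi,\partial_x\psi),
\end{equation}
where $\{f,g\}=f_xg_y-f_yg_x$. If $\ell<2\pi$, the flow is Lyapunov stable by Arnold's method, and solutions of the linearized equation satisfy $\|u^y(t)\|_{L^2}\lesssim\langle t\rangle^{-2}\|\omega_0\|_{H^3}$, see \cite{WZZ}. We use the Gevrey norms
$\|f\|_{\G^{\lambda,s}}=\|e^{\lambda\langle k,n\rangle^s}\widehat f(k,n)\|_{\ell^2}$.

\begin{theorem}\label{main}
Let $\ell,\lambda>0$ and $s,\eta\in(0,1)$. There is a sequence of real trigonometric polynomials $\omega_0$, odd in $y$, with $\epsilon:=\|\omega_0\|_{\G^{\lambda,s}}\to0$, whose solutions of \eqref{euler} satisfy
\begin{equation}
\|u^y(t)\|_{L^2}\geq\epsilon^{2+\eta}\qquad\text{for some }t\in[\epsilon^{-1+\eta},\epsilon^{-1-\eta}].
\end{equation}
Consequently, for every $\gamma>1$, the estimate
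\begin{equation}\label{false}
\|u^y(t)\|_{L^2}\leq C\|\omega_0\|_{\G^{\lambda,s}}\langle t\rangle^{-\gamma},\qquad t\ge0,
\end{equation}
fails on every neighborhood of $0$ in $\G^{\lambda,s}$, whatever the constant $C$.
\end{theorem}

\begin{remark}
The theorems quoted above give the analogue of \eqref{false} with $\gamma=2$. Here no integrable power survives. At $t\approx\epsilon^{-1}$ the linear theory predicts $\|u^y\|\approx\epsilon^3$, and we find essentially $\epsilon^2$.
\end{remark}

\begin{remark}
The theorem disproves uniform decay estimates. We do not prove that any single solution fails to converge as $t\to\infty$, and we do not treat the analytic class $s=1$. Our mechanism needs two degenerate streamlines with different speeds, so it does not decide the stability of monotone vortices in the plane.
\end{remark}

\subsection{Earlier obstructions to damping}
Near the Couette flow there are non-parallel steady states in $H^\sigma$, $\sigma<3/2$ \cite{LZ}. Deng--Masmoudi \cite{DM} proved instability in Gevrey classes with $s<1/2$; see also \cite{DZ}, and \cite{Bed} for plasmas. In these works the unstable high frequencies are placed in the data, which is possible only at low regularity. On the square torus there are steady states analytically close to the Kolmogorov flow \cite{CEW}. They come from a kernel of the linearized operator that is absent when $\ell<2\pi$. In Theorem \ref{main} the seed of the instability is created by the flow itself.

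\subsection{Main ideas of the proof}
\subsubsection{Threshold waves and their beat}
The continuous spectrum of the linearized operator ends at the speeds $\pm1$. Even for very smooth data, the lines $y=0,\pi$ emit waves $t^{-5/2}e^{iN(x\mp t)}$ that reach the whole domain. Their product $t^{-5}e^{2iNx}$ has speed $0$, so it resonates with the fluid at $y=\pi/2$.

\subsubsection{The echo cascade}
We add a perturbation of size $\eps$ and low wavenumber, which we call the medium. It passes the resonant signal to lower and lower wavenumbers, with a gain $\eps t/k$ at each step. This is the echo chain of \cite{BM,DM,DZ}. For $N\approx\log T$ and $\eps T=GN$, the total gain at time $T$ is an arbitrarily large power of $T$ if $G$ is large. The seed is only polynomially small.

\subsubsection{Isolating the cascade}
We use solutions whose time Fourier transforms have compact support, which eliminates transients. We also complexify the medium, so that only steps that lower the wavenumber remain, and we return to real data by analyticity in $\eps$.

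\subsubsection{From growth to instability}
We use Grenier's high order approximations \cite{Gre}. The time and the amplitude are chosen by a maximization, so no sharp growth rate is needed. The other tools are Kato smoothing \cite{Kato}, commuting vector fields in the spirit of \cite{WZZ,GNRS}, and a Newton scheme in analytic norms, as used for Landau damping in \cite{MV}.

\subsection{Organization}
In section \ref{setup} we construct the medium and state two propositions. In section \ref{proofmain} we deduce the theorem from them. Section \ref{stab} proves the first proposition, and sections \ref{beat} and \ref{cascade} prove the second. Section \ref{spec} contains the spectral theory.

\section{The linearized flow, the medium, and the main propositions}\label{setup}

\subsection{Notation}
Fix $m\in(2\pi/\ell)\Z$ with $m\geq2$. All vorticities are odd in $y$ and have $x$-frequencies $k\in m\Z$. This class is invariant under \eqref{euler}. We write $f=\sum f_k(y)e^{ikx}$ and expand $f_k$ in $\sin ny$, $n\ge1$. The norm of $H^\sigma_k$ has weight $(k^2+n^2)^{\sigma/2}$. Let $Z_b=\{|U|\leq b\}$ and
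\[
\Lambda=1+\Di,\quad D_0=\partial_t+U\partial_x,\quad L_0=\partial_t+U\partial_x\Lambda,\quad L_vf=L_0f+\{\Di v,f\}+\{\Di f,v\}.
\]
The operator $D_0$ is a derivation of the bracket. On the mode $k$ we have $L_0=\partial_t+ikJ$, where $J=J_k=U\Lambda$. For $k\ne0$, $J$ is self-adjoint for the equivalent inner product $\langle\Lambda f,g\rangle$, and $\|J\|\leq1$.

We choose, in this order, a small $\kappa>0$, the integer $j_0=\lceil C_0/\kappa\rceil$ with $C_0$ a large constant, and a large $G$. Then $N\in m\Z$ tends to $\infty$. The time $T$ is fixed in \eqref{defT} and equals $e^{N/\kappa}$ up to a factor $N^{O(1)}$. Set
\[
\eps_0=GN/T,\qquad T_1=T^{1-\kappa},\qquad t^\sharp=t+T^{1/2},\qquad d=N/m.
\]
We use three kinds of inequalities.
\begin{itemize}
\item $X\lesssim Y$ has a constant independent of $N,\kappa,G$.
\item $X\ls Y$ means $X\leq N^CY$, where $C$ may depend on $\kappa$, $G$ and the orders of derivatives.
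\item $X\la Y$ means $X\leq T^{C\kappa}Y$ for large $N$, with $C$ \emph{independent} of $\kappa$ and $G$.
\end{itemize}
Thus $N^{C}\la1$ and $C^N\la1$.

A function $h(t,y)$, $t\ge0$, is a \emph{symbol of order $\gamma$} if $|\partial_t^i\partial_y^jh|\ls\langle t\rangle^{\gamma-i}$ for all $i,j$. It is \emph{negligible} if this holds for all $\gamma$. If $h$ has order $\gamma$ and is supported in $Z_{1/2}$, and $p\neq0$ is a fixed integer, then asymptotic inversion gives
\begin{equation}\label{wkb}
\Di(e^{ikx+ipmtU}h)=e^{ikx+ipmtU}\widetilde h+\text{negligible},\qquad |k|\lesssim N,
\end{equation}
where $\widetilde h$ has order $\gamma-2$ and the same support.

\subsection{The linearized Kolmogorov flow}
For $k\neq0$ let
\[
\|f\|_{[k]}=\|f\|_{L^\infty_tL^2}+|k|^{1/2}\|\Di f\|_{L^2_tH^1_k}.
\]

\begin{lemma}\label{smooth}
Let $k,l\neq0$ and $\sigma\in\{3/4,1\}$, and let $W$ be supported in $Z_{1/2}$. If $(\partial_t+ikJ)f=S_1+S_2+e^{i(l-k)tU}W$, then on any interval $[0,\tau]$
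\begin{equation}\label{sm}
\|f\|_{[k]}\lesssim\|f(0)\|_{L^2}+\|S_1\|_{L^1L^2}+|k|^{-1/2}\|S_2\|_{L^2H^1_k}+|l|^{-\sigma}\|W\|_{L^2H^\sigma_l}.
\end{equation}
A weight $e^{-\Gamma t}$, $\Gamma\geq0$, may be inserted in all the norms. If $k=0$ and $S_2=0$, the bound holds for $\|f\|_{L^\infty L^2}$.
\end{lemma}

\begin{proof}
The case $W=0$ is proved in section \ref{spec}. For the last source, write $f=f^\flat+f^c$ with $D_0f^\flat=e^{i(l-k)tU}W$ and zero data. On $(0,\pi)$ use the coordinate $U$, with dual variable $\xi$. Then $f^\flat=e^{-iktU}F$ and
\begin{equation}\label{free}
\widehat F(t,\xi)=\int_0^t\widehat W(t',\xi-lt')\,dt',\qquad \|\Di f^\flat(t)\|_{H^1_k}^2\lesssim\int\frac{|\widehat F(t,\xi)|^2}{k^2+(\xi-kt)^2}\,d\xi .
\end{equation}
By Cauchy--Schwarz, $\|\sup_t|\widehat F|\|_{L^2_\xi}\lesssim|l|^{-\sigma}\|W\|_{L^2H^\sigma_l}$, which bounds $f^\flat$. The correction $f^c$ has the source $-ikU\Di f^\flat$, of type $S_2$. Hence
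\begin{equation}\label{corr}
\|f^c\|_{[k]}\lesssim|k|^{1/2}\|\Di f^\flat\|_{L^2H^1_k}.
\end{equation}
Decreasing weights can be inserted by causality.
\end{proof}

We write $\|S\|_\natural$ for the infimum of the source terms in \eqref{sm}, with $\sigma=1$, over all decompositions of $S$ into finitely many such terms.

\subsubsection{Band-limited solutions}
Let $\nu\in\{1,N\}$. A function $f(t)$, $t\in\R$, with $x$-frequencies $O(\nu)$ is \emph{$\nu$-tame} if, for all $r$ and $\lambda'$,
\[
\|f(t)\|_{H^r}\ls\langle t\rangle^{r+C},\qquad\|f(t)\|_{\G^{\lambda',s}}\leq\exp\big(C'(\nu\langle t\rangle)^s\big),
\]
with $C$ independent of $r$. The matrix $J$ is tridiagonal. Conjugating by $e^{\pm n}$ shows that the entries of $e^{-i\tau J}$ are $O(\min(1,e^{C|\tau|-|n-n'|}))$. So brackets, the linear flow and Duhamel integrals preserve tameness. All spectral and temporal cutoffs denoted by $\chi$ have Fourier transforms $O(e^{-|\tau|^{s'}})$ with $s'\in(s,1)$. In particular $e^{-iktJ}\chi(J)\sin y$ is tame.

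The \emph{band} of $f$ is the support of its Fourier transform in time, with $e^{-i\varpi t}$ having frequency $\varpi$. Bands add under products. Let $S$ be $\nu$-tame with band in an interval $I$. Solve $L_0f=S$ with zero data, and apply a multiplier $\chi(i\partial_t/\nu)$ equal to $1$ near $I$. The result is a $\nu$-tame solution with band in the $c\nu$-neighborhood of $I$, for any prescribed $c>0$. We call it the \emph{band-limited solution}.

If $f$ has band in $|k|[-b,b]$ and $b'>b$, division by $i(kU-\varpi)$ gives
\begin{equation}\label{ell}
f=\mathcal K*_t(D_0f)\qquad\text{on }\{|U|\geq b'\},
\end{equation}
where $\mathcal K(t,y)$ is Schwartz in $t$ and smooth in $y$, with bounds $\ls1$. Conversely, $D_0(\mathcal K*F)=F$ if $F$ has such a band and is supported in that set.

Fix a cutoff $\zeta(y)$ vanishing on $Z_{1/3}$ and equal to $1$ outside $Z_{2/5}$. Fix a smooth odd function $b(y)$ with $bU'=1$ on $Z_{1/2}$, and let $Y=b\,\partial_y+t\partial_x$.

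\begin{lemma}\label{Ylem}
Let $f,S$ be tame, with a single frequency $k\neq0$. Assume that $L_0f=S$ and that $f$ has band in $|k|[-\frac14,\frac14]$. Then, with norms on $[0,\infty)$,
\[
\mathcal N_r(f):=\sum_{i\leq r}\|Y^if\|_{[k]}\ls1+\sum_{i\leq r}\big(\|Y^iS\|_\natural+\|Y^i(\zeta S)\|_{L^2H^1}\big).
\]
\end{lemma}

\begin{proof}
We have $[D_0,Y]=ik(1-bU')$, and the iterated commutators of $Y$ with $U\Di$ map $H^{-1}$ to $H^1$. Hence
\[
L_0Y^rf=Y^rS+\sum_{i<r}(b_i+P_i)Y^if,
\]
where $b_i$ is supported outside $Z_{1/2}$ and $P_i:H^{-1}\to H^1$. On the support of $b_i$, \eqref{ell} gives $f=\mathcal K*(\zeta S-ik\zeta U\Di f)$. Also $Y(t)=Y(t-t')+ikt'$, and $\|Y^i\Di f\|_{L^2H^1}\ls\mathcal N_i(f)$. Negative times contribute $\ls1$ by tameness. So the sum is a source of type $S_2$, controlled by $\mathcal N_{r-1}(f)$ and $\zeta S$. Apply Lemma \ref{smooth} and induct on $r$.
\end{proof}

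\subsubsection{Threshold waves}
The next lemma is proved in section \ref{spec}. A symbol with values in distributions is one for which each time derivative obeys the symbol bound in some $H^{-r}$.

\begin{lemma}\label{thr}
Let $2\le k\lesssim N$.

(i) Assume that $\|h\|_{H^r}\ls1$ for all $r$, and that $h$ has spectral support for $J$ in $[\frac9{10},1]$. Then $e^{ikt}e^{-iktJ}h$ is a symbol of order $-5/2$ for $t\in\R$, with values in distributions. It is an ordinary symbol on $\{U\leq4/5\}$.

(ii) Let $h=\chi(J)\sin y$, where $\chi$ is real, supported in $(\frac9{10},\frac{11}{10})$, and equal to $1$ near $1$. Then this symbol equals $a(t)\Delta\alpha$ up to order $-7/2$, and $a(-t)=\overline{a(t)}$. Here $(J-1)\Delta\alpha=0$, $\|\alpha\|_{H^{-1}}\lesssim1$, and on $(0,\pi]$
\begin{equation}\label{alpha}
\alpha(y)=-\gamma_k\,\frac{k_\flat\sinh k_\flat(\pi-y)+\frac12\cot\frac y2\,\cosh k_\flat(\pi-y)}{\cosh k_\flat\pi},\qquad k_\flat=\sqrt{k^2-1},\quad\gamma_k\approx k^{-1}.
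\end{equation}

(iii) For $k=N$ there is $t_*=e^{N/\kappa}N^{O(1)}$ such that $|a(t)|\geq N^{-C}t_*^{-5/2}$ whenever $|t-t_*|\leq N^{-C}t_*$.
\end{lemma}

The reflection $y\mapsto\pi-y$ sends $J$ to $-J$ and gives the corresponding statements at the threshold $-1$. We fix such a $\chi$, supported in $(\frac{99}{100},\frac{101}{100})$, and set
\begin{equation}\label{defT}
T=3t_*.
\end{equation}

\subsection{The medium}
Let $M=M_1=e^{-imx}e^{imtJ}\chi_0(J)\sin y$, where $\chi_0=1$ near $0$ and $\operatorname{supp}\chi_0\subset(-\frac1{40},\frac1{40})$. For $2\leq j\leq j_0$, let $M_j$ be the band-limited solution of
\[
L_0M_j=-\sum_{0<i<j}\{\Di M_i,M_{j-i}\}.
\]
It has frequency $-jm$, and we can keep its band inside $jm[-\frac1{20},\frac1{20}]$.

\begin{lemma}\label{medium}
Up to negligible terms, $M_j=e^{-ijm(x-tU)}g_j$, where $g_j$ is a symbol of order $0$ supported in $Z_{1/10}$. Moreover $g_1-g(y)$ has order $-1$ for a smooth function $g$, and $g(\pi/2)\neq0$.
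\end{lemma}

\begin{proof}
We induct on $j$. The phases in the source are proportional, so the bracket produces no factor $t$. By \eqref{wkb}, the source has the stated form with order $-2$. Lemma \ref{Ylem} gives $\mathcal N_r(M_j)\ls1$ for all $r$, so the amplitude is smooth and bounded on $Z_{1/2}$.

Since $t\partial_x=Y-b\partial_y$, we also have $\|M_j\|_{H^{-r}}\ls\langle t\rangle^{-r}$. Outside $Z_{1/15}$, \eqref{ell} and local elliptic regularity gain two derivatives at a time, so $M_j$ is negligible there. The equation and \eqref{wkb} then show, by induction on the number of time derivatives, that $\partial_tg_j$ has order $-2$.

Let $\chi_1$ be supported where $\chi_0=1$. On $M$ the operator $\chi_1(J)$ is a multiplier in time, and it acts asymptotically as multiplication by $\chi_1(U)$. Conservation of the norm gives $\int\chi_1(U)^2|g|^2\,dy\approx\int\chi_1^2\,d\mu$, where $\mu$ is the spectral measure. Its density is positive at $0$ by Lemma \ref{jacobi}, so $g(\pi/2)\neq0$.
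\end{proof}

\subsection{Norms and the main propositions}
Let $\|f\|_{[0]}=\sup_t(\|f\|_{L^2}+T^{1/4}\|\partial_y^{-1}f\|_{L^2})$. For $R\geq1$ and $\Gamma\geq0$, on an interval $[0,\tau]\subset[0,T]$, define
\begin{align*}
\|f\|_\Gamma&=\sum_kR^{|k|/m}\|e^{\Gamma(\tau-t)}f_k\|_{[k]},\\
\|S\|_\Gamma^*&=\sum_kR^{|k|/m}\int_0^\tau e^{\Gamma(\tau-t)}\big(\|S_k\|_{L^2}+\mathbf 1_{k=0}T^{1/4}\|\partial_y^{-1}S_0\|_{L^2}\big)dt.
\end{align*}
We write $\|f\|_{\Gamma,\tau}$ when $\tau$ matters, and $|h|_R=\sum_k R^{|k|/m}\|h_k\|_{L^2}$ for data.

A function is \emph{localized} if, for all $i,j$ and with $A$ independent of them,
\[
\sum_k R^{|k|/m}\sup_t\,(t^\sharp)^{-j}\|k^i\partial_y^jf_k\|_{L^2}\leq T^{A+5\kappa(i+j)}.
\]
For such functions $\partial_x$ costs a factor $\la1$ and $\partial_y$ a factor $\la t^\sharp$, up to errors $O(T^{-\infty})$, which we do not display. Tame functions are localized when $R\le G$. Whenever they are used as coefficients or data, we cut them off smoothly to $n\leq T^\kappa t^\sharp$. This changes them by $O(T^{-\infty})$.

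For $\eps_1,\eps_2\in\C$ let $V=\eps_1M+\eps_2\overline M$, and consider the initial data
\begin{equation}\label{data}
v(0)=\sum_{j\leq j_0}\big(\eps_1^jM_j(0)+\eps_2^j\overline{M_j(0)}\big).
\end{equation}
The principal part of $\{\Di f,V\}$ is
\[
\mathcal Rf=imtU'\big(\eps_1g\,e^{-im(x-tU)}-\eps_2\overline g\,e^{im(x-tU)}\big)\partial_x\Di f.
\]
The \emph{variations} of a background $v$ in a direction $h$ are defined by
\begin{equation}\label{var}
L_vf_1=0,\quad f_1(0)=h;\qquad L_vf_n=-\sum_{0<i<n}\{\Di f_i,f_{n-i}\},\quad f_n(0)=0.
\end{equation}
We write $f_2[h,h']$ for the symmetric bilinear form of $f_2$. Directions $h$ are always trigonometric polynomials with $|k|\leq2N$ and $n\leq T^{1/2+\kappa}$.

\begin{proposition}\label{propS}
There are constants $C_*,C_1$ with the following properties. Let $e=\max|\eps_i|\leq T^\kappa\eps_0$, $1\le R\leq T^\kappa G$, $\Gamma_0=C_*e/R$, and $K=T^{3/2+C_1\kappa}$.

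(i) If $f'$ is localized, then
\begin{equation}\label{bil}
\|\{\Di f,f'\}\|^*_{\Gamma+\Gamma'}\la T^{3/2}\|f\|_\Gamma\|f'\|_{\Gamma'},\qquad\|\{\Di V,f'\}\|_\Gamma^*\la T^{-1/4}\|f'\|_\Gamma.
\end{equation}
For any $f$ we have $\|\{\Di f,V\}-\mathcal Rf\|^*_\Gamma\la T^{-1/4}\|f\|_\Gamma$. The solution of $L_0F=\mathcal Rf$, $F(0)=0$, satisfies
\begin{equation}\label{react}
\|F\|_\Gamma\la\sum_{l\neq0}R^{|l|/m}|l|^{1/4}\|e^{\Gamma(\tau-t)}\Di f_l\|_{L^2H_l^{3/4}}+T^{-1/4}\|f\|_\Gamma.
\end{equation}

(ii) Let $\Gamma\geq\Gamma_0$, and let $f^0$ solve $L_0f^0=S$. If $L_0f+\{\Di f,V\}=S$ and $f(0)=f^0(0)$, then $\|f\|_\Gamma\la\|f^0\|_\Gamma$. The same holds for localized solutions of $L_vf=S$, if $v-V$ is localized and $K\|v-V\|_0\leq1$.

(iii) Let $R\geq Ge/\eps_0$. There is a function $v$ with data \eqref{data} that solves \eqref{euler} on $[0,T]$ up to an error $e^{-T^2}$, with $\|v-V\|_0\la T^{-7/4}$. Its variations exist, and
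\[
\|f_1[h]\|_0\leq T|h|_R,\qquad\|f_2[h,h']\|_0\leq T^3|h|_R|h'|_R.
\]
These functions are holomorphic in $(\eps_1,\eps_2)$, and their construction commutes with translations in $x$. If $R\le G$ and $|h|_R$ is at most a power of $T$, they are localized.

(iv) Let $\eps_1=\eps_2\in(0,\eps_0]$, $R=1$, and let $h$ be real with $|h|_1\lesssim1$. Let $D=\sum_{n\leq n_1}\delta^nf_n$ with $n_1$ fixed and $0\le\delta\le1$. Assume that $K\|D\|_{0,\tau}\leq1$, and that $v+D$ solves \eqref{euler} on $[0,\tau]$ up to an error at most $T^{-A_0}$ in $\|\cdot\|_0^*$, where $A_0=A_0(\kappa,G)$ is large. Then the velocity of the exact solution with the same data is within $T^{-10}$ of that of $v+D$ in $L^\infty L^2$.
\end{proposition}

\begin{proposition}\label{propG}
If $\kappa$ is small and $G\geq G(\kappa)$, then for large $N$ there are $\eps_1=\eps_2\in[\eps_0/2,\eps_0]$ and a real direction $h$ with $\|h\|_{\G^{\lambda,s}}\leq1$ such that, with $R=1$,
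\[
\|f_1\|_{0,T}+\|f_2\|_{0,T}\geq T^{100}.
\]
\end{proposition}

\section{Proof of the main theorem}\label{proofmain}

Take $v$ and $h$ from Proposition \ref{propG}, and let $R=1$. We may enlarge $C_1$ so that $T^{-\kappa}K$ dominates the constants in \eqref{bil} multiplied by those in Proposition \ref{propS} (ii).

{\bf Step 1: choice of the time.} Let $\mu=10T^{-1}\log T$. Since $\Gamma_0T\lesssim G\kappa\log T$, there is $n_0\ge2$, independent of $N$, with $n_0\mu\geq\Gamma_0$. Set
\[
\mathcal A(t)=\max_{n\leq n_0}(K\|f_n\|_{0,t})^{1/n}.
\]
Then $\mathcal A(T)\geq T^{50}$. Induction with the rates $n\Gamma_0$ gives
\begin{equation}\label{crude}
K\|f_n\|_{0,t}\leq(T^3e^{\Gamma_0t})^n\qquad\text{for each fixed }n.
\end{equation}
Let $\tau$ maximize $\mathcal A(t)e^{-\mu t}$ on $[0,T]$, and put $\mathcal A=\mathcal A(\tau)$. Then $\mathcal A\geq T^{40}$, so $\tau>T_1$ by \eqref{crude}.

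For $n\leq n_0$ and $t\le\tau$ we have $K\|f_n\|_{0,t}\leq\mathcal A^ne^{-n\mu(\tau-t)}$. Splitting $[0,\tau]$ into intervals of length $1/\mu$ gives
\begin{equation}\label{gren}
K\|f_n\|_{n\mu,\tau}\leq C_n(\mathcal A\log T)^n.
\end{equation}
For $n>n_0$ the rate $n\mu$ exceeds $\Gamma_0$. So \eqref{gren} extends to every fixed $n$ by induction, using \eqref{var} and Proposition \ref{propS} (i), (ii).

{\bf Step 2: choice of the amplitude.} Let $\vartheta=T^{-\kappa/n_0}$, $0\le\delta\leq\vartheta/\mathcal A$, and $D=\sum_{n\leq n_1}\delta^nf_n$. By \eqref{gren}, $K\|D\|_{0,\tau}\leq1$. The error of $v+D$ consists of terms of order greater than $n_1$ in $\delta$. It is at most $T^{-A_0}$ if $n_1$ is a large fixed number, so Proposition \ref{propS} (iv) applies.

For some $n\leq n_0$ we have $K(\vartheta/\mathcal A)^n\|f_n\|_{0,\tau}=\vartheta^n\geq T^{-\kappa}$. The supremum of a polynomial of fixed degree controls its coefficients. We can therefore choose $\delta$ with
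\[
cT^{-\kappa}\leq K\|D\|_{0,\tau}\leq1.
\]

{\bf Step 3: the vertical velocity.} The data $\delta h$ of $D$ are $O(T^{-40})$. By Proposition \ref{propS} (i), the terms other than $\mathcal RD$ in the equation for $D$ contribute at most $\frac12\|D\|_0$ to its norm. Let $u^y_D=\partial_x\Di D$. Interpolating $H^{3/4}$ between $L^2$ and $H^1$ in \eqref{react}, and using that $D$ is localized, we get
\[
\|D\|_0\la\|u^y_D\|_{L^2([0,\tau];L^2)}^{1/4}\|D\|_0^{3/4}.
\]
Hence $\|u^y_D\|_{L^2([0,\tau];L^2)}\geq T^{-3/2-C\kappa}$.

The interval $[0,T_1]$ contributes $O(T^{-30})$ to this norm, by \eqref{crude}. On $[T_1,T]$ the vertical velocity of $v$ is $\la T^{-7/4}$ in $L^2L^2$, by Lemma \ref{medium}, \eqref{wkb} and Proposition \ref{propS} (iii). So the exact solution satisfies
\[
\|u^y(t)\|_{L^2}\geq T^{-2-C\kappa}\qquad\text{for some }t\in[T_1,T].
\]
The $M_j$ are $1$-tame, so the data $v(0)+\delta h$ have $\G^{\lambda,s}$ norm comparable to $\eps_0=GN/T$. Theorem \ref{main} follows by taking $\kappa$ small in terms of $\eta$. \qed

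\section{Bounds near the medium: proof of Proposition \ref{propS}}\label{stab}

\subsection{The bilinear bounds}
Let $\psi=\Di f$. We have $\|k\psi_k\|_{L^\infty}\lesssim|k|^{1/2}\|\psi_k\|_{H^1_k}$ and $\|\partial_y\psi_k\|_{L^\infty}\lesssim\|f_k\|_{L^2}$. The $x$-average of $\{\psi,f'\}$ is the $y$-derivative of the average of $f'\partial_x\psi$. With Cauchy--Schwarz in time, these facts give the first bound in \eqref{bil}. The second follows from $|\partial_x\Di M|\ls\langle t\rangle^{-2}$ and $|\partial_y\Di M|\ls\langle t\rangle^{-1}$.

By Lemma \ref{medium}, $\{\psi,V\}-\mathcal Rf$ is $\nabla\psi$ times coefficients of size $\ls e$, which shift $k$ by $\pm m$. The nonzero modes of $f$ contribute $\la eT^{1/2}T^{1/4}\|f\|_\Gamma$. The zero mode contributes $\la eT\,T^{-1/4}\|f\|_\Gamma$.

Each term of $\mathcal Rf$ has the form $e^{i(l-k)tU}W$, with $k=l\pm m$ and
\begin{equation}\label{Wb}
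\|W(t)\|_{H^\sigma_l}\lesssim et|l|\,\|\psi_l(t)\|_{H_l^\sigma}.
\end{equation}
An integration by parts gives $\|\partial_y^{-1}(\mathcal Rf)_0\|_{L^2}\lesssim e\|\psi_{\pm m}\|_{H^1}$. Now \eqref{react} follows from Lemma \ref{smooth}, and (i) is proved.

\subsection{The echo bound}
By (i), it suffices for (ii) to treat $L_0f+\mathcal Rf=S$ and to control
\[
\mathcal Z=\sum_{k\ne0}R^{|k|/m}|k|^{1/2}\|e^{\Gamma(\tau-t)}\psi_k\|_{L^2H^1_k}.
\]
By \eqref{free}, \eqref{corr} and \eqref{Wb}, the action of mode $l$ on mode $k=l\pm m\neq0$ is bounded by the supremum over $\xi$ of the $L^2(dt\,dt')$ norm of
\[
\mathbf 1_{t'<t}\,\frac{R^{(|k|-|l|)/m}\,e^{-\Gamma(t-t')}\;e\,t'|l|}{(|k|+|\xi-kt|)(|l|+|\xi-lt'|)}.
\]
Where $|kt-lt'|\geq mt'/2$, one factor in the denominator is at least $mt'/4$. This region contributes $\lesssim ReT^{1/2}$, which is small.

In the remaining region we have $|k|<|l|$ and $t-t'\geq mt'/(2|k|)$, so the numerator is $\lesssim e|k||l|/(R\Gamma)$. The reciprocal of the denominator has norm $\lesssim|kl|^{-1}$. This region contributes $\lesssim e/(R\Gamma)\leq1/C_*$.

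For large $C_*$ we conclude that $\mathcal Z\lesssim\|f^0\|_\Gamma$. Then \eqref{react} bounds the rest of the norm, and the small terms in (i) are absorbed. For $L_v$, the additional terms are absorbed by \eqref{bil} if $C_1$ is large. This proves (ii).

\subsection{Construction of solutions}
The transport terms lose one derivative, so we use a scale of analytic norms. Let $\Xi=T^\kappa$ and
\[
\sigma(t)=\frac1{\Xi^{2}t^\sharp},\qquad w_k(t,n)=\sigma(t)n-C|k|\int_0^t\sigma .
\]
For $\frac12\Xi^{-1}\le\rho\leq1$, insert the factor $e^{\rho|k|/\Xi}$ in $\|f\|_\Gamma$, and add the term
\[
T^{-1}\sum_kR^{|k|/m}e^{\rho|k|/\Xi}\sup_te^{\Gamma(\tau-t)}\|e^{\rho w_k}f_k\|_{L^2}.
\]
Call the result $\tn f_\rho$, and define $\tn S^*_\rho$ in the same way. The total weight $e^{\rho(|k|/\Xi+w_k)}$ is submultiplicative. For large $C$, the flow of $L_0$ does not increase the energy with this weight. A polynomial bound on $\tn f_\rho$ implies that $f$ is localized.

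{\bf Step 1.} The solution of $L_0f+\{\Di f,V\}=S$ satisfies (ii) in these norms, with the data and $\tn S_\rho^*$ on the right. The proof of (ii) is unchanged for the first part of the norm. For the added term we use the energy inequality and Young's inequality, with $\|\widehat{\partial_yM}\|_{\ell^1}\la\langle t\rangle(t^\sharp)^{1/2}$ and $\|\widehat{\partial_xM}\|_{\ell^1}\la(t^\sharp)^{1/2}$.

Frequencies of $f$ with $w_k\leq1$ contribute $\la eT^2\la T$ times the first part of the norm. This is why the factor $T^{-1}$ was included. Frequencies with $w_k>1$ satisfy $n\gtrsim t^\sharp+|k|t$. There $\partial_x\Di$ gains $(\langle t\rangle t^\sharp)^{-1}$ and $\partial_y\Di$ gains $(t^\sharp)^{-1}$. They give a Gronwall coefficient with integral $\la eT^{1/2}$.

{\bf Step 2.} For $\rho'>\rho$ we claim that
\begin{equation}\label{CK}
\tn{\{\Di f,f'\}}^*_{\rho,[0,t]}\leq\frac1{\rho'-\rho}\int_0^t\beta(t')\,\tn{f'}_{\rho',[0,t']}\,dt',\qquad\int_0^T\beta\la T^{3/2}\tn f_\rho .
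\end{equation}
Time weights add as in \eqref{bil}, and $\int\beta\la T^{-1/4}$ when $f=V$.

Indeed, in the added term $\partial_x$ costs $\la(\rho'-\rho)^{-1}$ and $\partial_y$ costs $\la t^\sharp(\rho'-\rho)^{-1}$. The same holds in the first part of the norm. For $n\leq\Xi^4t^\sharp(1+|k|)$ this follows from the weight in $k$, and for larger $n$ we have $ne^{-\rho w_k}\leq T^{-10}$.

It remains to bound the Fourier coefficients of the velocity of $f$ in weighted $\ell^1$. For $w_k\leq1$ this is done as in (i). For $w_k>1$ and $t\ge1$, the vertical component is $\la T\tn f_\rho\,t^{-1}(t^\sharp)^{-1/2}$, and for $t\le1$ it is $\lesssim T\tn f_\rho$. The horizontal component is $\la T\tn f_\rho(t^\sharp)^{-1/2}$. Integration in time gives \eqref{CK}. For $f=V$ the two components are $\la e\langle t\rangle^{-2}(t^\sharp)^{1/2}$ and $\la e\langle t\rangle^{-1}(t^\sharp)^{1/2}$.

{\bf Step 3.} Assume that $K\tn{v-V}_\rho\lesssim1$, with rate $0$. In $L_v$, the term $\{\Di f,v-V\}$ is a small operator at radii up to $\rho-\Xi^{-2}$. We treat the transport term $\{\Di v,f\}$ by iteration, losing a radius $\Xi^{-2}/j$ at each of $j$ steps. By \eqref{CK} and time ordering, the $j$th term has a factor at most $(T^{C\kappa}j\Xi^2\int\beta)^j/j!$. This is summable if $C_1$ is large. So $L_v$ has a solution operator that loses a radius $2\Xi^{-2}$ and has norm $\la e^{\Gamma_0T}$ at rate $0$.

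We can now run Newton's method. The error $\mathfrak e$ is replaced at each step by $\la e^{2\Gamma_0T}T^{3/2}\mathfrak e^2$. If this is initially less than $T^{-\kappa}\mathfrak e$, then $3\log_2T$ steps give an error $e^{-T^2}$, with a total loss of radius $o(\Xi^{-1})$.

For (iii) we have $e^{\Gamma_0T}\le e^{C_*N}\la1$. We start from $V$ at radius $1$. The error $\{\Di V,V\}$ is $O(e^2\langle t\rangle^{-2})$, and the mismatch in the data is $O(e^2)$, so $\mathfrak e\la T^{-7/4}$. The variations are then obtained at radius $1/2$. Every step is holomorphic in $(\eps_1,\eps_2)$ and commutes with translations.

For (iv), $e^{\Gamma_0T}$ is a fixed power of $T$. The function $D$ and its error are polynomially bounded at a fixed radius. By log-convexity in $\rho$, their norms at radius $\Xi^{-1}$ are comparable to their original norms, up to $O(T^{-\infty})$. Newton's method gives an approximate solution within $T^{-20}$ of $v+D$, with error $e^{-T^2}$ and bounded velocity gradient. The usual $L^2$ estimate for the difference of two velocities loses only $e^{CT}$, which completes the proof. \qed

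\section{The threshold waves and their beat}\label{beat}

Until subsection \ref{real} we take $\eps_1=\eps:=\eps_0$, $\eps_2=0$ and $R=G$. The background then only lowers wavenumbers. The \emph{level} of a term is its order in $\eps$.

\subsection{The first variation}
Let $A_0^\pm=e^{iNx}e^{-iNtJ}\chi(\pm J)\sin y$. For $1\le j\leq j_0$, let $A_j^\pm$ be the band-limited solution of
\begin{equation}\label{Aj}
L_0A_j^\pm+\sum_{i=1}^j\big(\{\Di M_i,A_{j-i}^\pm\}+\{\Di A_{j-i}^\pm,M_i\}\big)=0.
\end{equation}
It is $N$-tame with frequency $k_j=N-jm$, and we keep its band inside $\pm N[\frac{19}{20},\frac{21}{20}]$.

A function is \emph{oscillatory of order $\gamma$} if it is a finite sum of terms $e^{ikx-i\varpi t+ipmtU}h$, with $p\geq1$ and $h$ a symbol of order $\gamma$ supported in $Z_{1/10}$. The order of a bracket is at most the sum of the orders plus one. In explicit formulas, $M_i$ stands for its oscillatory part from Lemma \ref{medium}.

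\begin{lemma}\label{first}
For $t\ge0$ and up to negligible terms, $A_j^\pm=P_j^\pm+O_j^\pm$. Here $P_j^\pm$ is a solution of $L_0P=0$ as in Lemma \ref{thr} (i), at the threshold $\pm1$, and
\[
O_j^\pm=\sum_{i=1}^j\{\varphi_{j-i}^\pm,M_i\}+r_j^\pm .
\]
The function $\varphi_j^\pm$ is $e^{ik_j(x\mp t)}$ times a symbol of order $-5/2$, and it solves $D_0\varphi_j^\pm=-\Di P_j^\pm$ on $Z_{1/2}$. The remainder $r_j^\pm$ is oscillatory, of order $-7/2$ if $j=1$ and of order $-5/2$ if $j\geq2$.
\end{lemma}

\begin{proof}
We induct on $j$ and consider the sign $+$. The source in \eqref{Aj} is oscillatory of order $-3/2$. Each phase is the sum of some $k_{j'}(x-t)$ and a multiple of $x-tU$. So $D_0$ applied to the phase gives $k_{j'}(U-1)$, which does not vanish on $Z_{1/2}$. By \eqref{wkb}, an asymptotic series gives an oscillatory solution $O_j$, up to a negligible error. The same division defines $\varphi_j$.

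We have $D_0\{\varphi,M_i\}=-\{\Di P,M_i\}+\{\varphi,D_0M_i\}$, and $D_0M_i$ has order $-2$. So the source for $r_j$ has order $-7/2$ if $j=1$. For $j\ge2$ it also contains brackets involving $O_{j-i}$, which have order $-5/2$.

By Duhamel's formula from $t=\infty$, $A_j-O_j=e^{ik_jx}e^{-ik_jtJ}h$ up to a negligible term, with $\|h\|_{H^r}\ls1$. Apply a multiplier in time that vanishes on $N[\frac{93}{100},\frac{107}{100}]$. It kills $A_j$ and makes $O_j$ negligible. Since the norm is conserved, it also kills $e^{-ik_jtJ}h$. So $h$ has spectral support in $[\frac9{10},1]$.
\end{proof}

The source of the mixed second variation, at level $j\leq j_0$, is
\[
S_j=-\sum_{i=0}^j\big(\{\Di A_i^+,A_{j-i}^-\}+\{\Di A^-_{j-i},A_i^+\}\big).
\]
It has frequency $2N-jm$ and band in $N[-\frac1{10},\frac1{10}]$. By Lemma \ref{first}, $\|S_j(t)\|_{H^r}\ls\langle t\rangle^{r+C}$ for $t\geq0$, with $C$ independent of $j$ and $r$.

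Fix a Schwartz function $\theta_0$ with compactly supported Fourier transform and $\theta_0(t)=1+O(t^{100})$. Let $\theta(t)=\theta_0(t/T_1)$. We treat $\theta S_j$ and $(1-\theta)S_j$ separately.

\subsection{Early times}
Let $W_j$, $0\le j\leq j_0$, be the band-limited solutions of \eqref{Aj} with right-hand side $\theta S_j$. We keep their bands inside $N[-\frac15,\frac15]$.

\begin{lemma}\label{early}
We have $\mathcal N_r(W_j)\ls T^CT_1^{r+j}$, with $C$ independent of $j$ and $r$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{Ylem}. The source $\theta S_j$ contributes $T^CT_1^r$, and the negligible parts of the $M_i$ contribute $\ls1$. On $Z_{1/2}$ we have
\[
\{f,f'\}=U'(\partial_xf\,Yf'-Yf\,\partial_xf'),
\]
and $Y$ does not act on the phase of $M_i$. So $Y^r\{\Di W_{j-i},M_i\}$ is a source of the third type in Lemma \ref{smooth}, and $Y^r\{\Di M_i,W_{j-i}\}$ lies in $L^1L^2$. Both are $\ls\mathcal N_{r+1}(W_{j-i})$, and both vanish on the support of $\zeta$. Induct on $j$.
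\end{proof}

Thus the terms of level greater than $j_0$ that $\sum\eps^jW_j$ leaves in the equation are $\ls T^C(\eps T_1)^{j_0}$. This is at most $T^{-10}$ if $C_0$ is large.

\subsection{Late times}
Call a source an \emph{error} if the solution of $L_0f=S$ with zero data satisfies $\|f\|_0\la G^{2d}T^{-11/2}$. By Lemma \ref{smooth}, the term $\eps^je^{ikx-i\varpi t+ipmtU}h$, with $N\le k\le2N$, is an error if
\begin{equation}\label{err}
\sup_t\|h(t)\|_{H^1}\la T^{-6+\min(j,2)},
\end{equation}
provided that $p=0$ or that $h$ is supported in $Z_{1/10}$. Let $M_*=\sum\eps^jM_j$, $S_*=\sum\eps^jS_j$ and $\varphi^\pm=\sum\eps^j\varphi_j^\pm$.

\begin{lemma}\label{late}
There is a localized function $E$, with modes $k\geq2N-3j_0m$ and $E(0)=O(T^{-50})$, such that
\begin{equation}\label{lateeq}
(1-\theta)S_*-L_{M_*}E=e^{i(2N-m)x+imtU}B_1(t,y)+\text{errors}.
\end{equation}
The function $B_1$ is supported in $Z_{1/10}$, and $\|B_1\|_{H^2}+T_1\|\partial_tB_1\|_{H^2}\la\eps T^{-4}$. Moreover
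\begin{equation}\label{seed}
|B_1(t,\pi/2)|\geq\eps T^{-4-C\kappa}\qquad\text{for }|t-t_*|\leq N^{-C}t_*.
\end{equation}
\end{lemma}

\begin{proof}
Terms of level greater than $j_0$ are errors. So are negligible terms, since they carry a factor $O((\langle t\rangle/T_1)^{99})$. Note that $(1-\theta)\langle t\rangle^{-\gamma}\la T^{-\gamma}$ for $0\le\gamma\le10$.

{\bf Step 1: products of threshold waves.} Let $S^{(0)}$ be the part of $(1-\theta)S_j$ formed from the waves $P^\pm$. Near any point, one of the two factors is smooth. So $S^{(0)}\la T^{-5}$ in some $H^{-r}$, and in every $C^r(Z_{1/2})$. For $j=0$, its time derivative is $\la T^{-6}$ in the same sense. Define
\[
q^{(i)}=\mathcal K*(\zeta S^{(i)}),\qquad S^{(i+1)}=\partial_t(\Delta+1)^{-1}q^{(i)} .
\]
Since $\Lambda^{-1}=1-(\Delta+1)^{-1}$, we have
\[
L_0\Lambda^{-1}\sum_{i<I}q^{(i)}=S^{(0)}-\sum_{i<I}(1-\zeta)S^{(i)}-S^{(I)}.
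\]
Each step gains two derivatives, because $\partial_t$ can be placed on $\mathcal K$. For large $I$ the last two terms satisfy \eqref{err}, except for $(1-\zeta)S^{(0)}$ at level $0$. We let $E_j'=\Lambda^{-1}\sum_{i<I} q^{(i)}$ for $j\ge1$.

At level $0$, Lemma \ref{thr} (ii) gives
\[
S^{(0)}=(1-\theta)|a|^2e^{2iNx}\,2iNU\,Q+O(T^{-6+C\kappa}).
\]
To compute $Q$, let $\beta(y)=\alpha(\pi-y)$. On $(0,\pi)$ we have $\Lambda\Delta\alpha=\alpha/(1-U)$ and $\Lambda\Delta\beta=\beta/(1+U)$, with $\Delta$ taken on mode $N$. A direct calculation then gives
\begin{equation}\label{Q}
Q=\frac{\alpha\beta'-\alpha'\beta}{1-U^2}-\frac{2U'\alpha\beta}{(1-U^2)^2}\qquad\text{on }(0,\pi).
\end{equation}
In particular $Q$ is smooth where $U=0$. We define $E_0'$ as above, with the extra term $(1-\theta)|a|^2\Lambda^{-1}(e^{2iNx}(1-\zeta)Q)$. Then $L_0E'_0-S^{(0)}$ is an error, and on $Z_{1/2}$
\[
\Di E_0'=(1-\theta)|a|^2(\Delta+1)^{-1}(e^{2iNx}Q)+O(T^{-6+C\kappa}).
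\]
Among the interactions of $E'=\sum\eps^jE_j'$ with the medium, only $\eps\{\Di E_0',M\}$ is not an error.

{\bf Step 2: oscillatory terms.} Let $\psi^\pm=\sum\eps^j\Di P_j^\pm$. By Lemma \ref{first}, the rest of $(1-\theta)S_*$ is, up to errors,
\[
-(1-\theta)\big(\{\psi^+,\{\varphi^-,M_*\}\}+\{\psi^-,\{\varphi^+,M_*\}\}\big).
\]
Indeed, the omitted terms have order $-5$ at level $1$ and order $-4$ at higher levels.

Let $E''=(1-\theta)\{\varphi^+,\{\varphi^-,M_*\}\}$, whose double bracket has order $-3$. In $L_{M_*}E''$, the terms other than $D_0E''$ satisfy \eqref{err}, and so does the term in which $D_0$ falls on $M_*$. The Jacobi identity gives
\[
\{\varphi^+,\{\psi^-,M_*\}\}-\{\psi^-,\{\varphi^+,M_*\}\}=\{\{\varphi^+,\psi^-\},M_*\},
\]
which has order $-4$. Therefore, with $E=E'+E''$, the left side of \eqref{lateeq} equals, up to errors,
\[
-\eps(1-\theta)|a|^2\{e^{2iNx}H,M\}+\eps\theta'\{\varphi_0^+,\{\varphi_0^-,M\}\},
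\]
where, with $\Delta$ taken on mode $2N$,
\[
H=(\Delta+1)^{-1}Q-\Big(\frac{\alpha\beta'}{1-U}-\Big(\frac{\alpha}{1-U}\Big)'\beta\Big).
\]
This defines $B_1$ and gives its upper bounds.

{\bf Step 3: the beat does not vanish.} Let $\Pi=\alpha(\pi/2)^2$. By \eqref{alpha}, $\Pi\approx e^{-N\pi}$. On $[\frac\pi6,\frac{5\pi}6]$ we have $\alpha\beta\approx\Pi$, $\alpha'/\alpha=-N+O(1)$ and $\beta'/\beta=N+O(1)$. So the second term of $H$ equals $-2N\Pi(1+O(N^{-1}))$ at $\pi/2$.

The Green function of $\Delta+1$ with pole at $\pi/2$ is $O(N^{-1}e^{-(2N-1)|y-\pi/2|})$. By \eqref{Q}, the part of $Q$ in $[\frac\pi6,\frac{5\pi}6]$ contributes $O(\Pi/N)$. Within distance $\pi/5$ of $0$ or $\pi$, $Q$ is a distribution of size $\ls e^{-4N\pi/5}$. This part contributes $\ls e^{-7N\pi/5}$. Hence $|H(\pi/2)|\approx Ne^{-N\pi}$.

For $t\approx T$ we have $\theta,\theta'=O(T^{-\infty})$, and so
\[
B_1(t,\pi/2)=2Nm\,\eps t|a(t)|^2(U'gH)(\pi/2)+O(\eps T^{-5+C\kappa}).
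\]
Now \eqref{seed} follows from Lemmas \ref{thr} (iii) and \ref{medium}.
\end{proof}

\section{The cascade: proof of Proposition \ref{propG}}\label{cascade}

\subsection{One echo}
Let $\mathcal G_k=(\partial_y^2-k^2+1)^{-1}\delta_{\pi/2}$, with Dirichlet conditions on $(0,\pi)$. Then $|\mathcal G_k(\pi/2)|\approx k^{-1}$.

\begin{lemma}\label{echo}
Let $N\leq k<2N$ and $l=k+m$. Let $B$ be supported in $Z_{1/10}$, and assume that its Fourier transform in $U$ satisfies $|\widehat B|+T_1|\partial_t\widehat B|\leq\mathfrak a\langle\xi\rangle^{-2}$. If $(\partial_t+ikJ)f=e^{imtU}B$ and $f(0)=0$, then
\[
\|\Di f-z(t)\mathcal G_k\|_{L^2([0,T];H^1)}\la T^{3/8}\mathfrak a,\qquad z(t):=\frac{2\pi}lB\Big(\frac{kt}l,\frac\pi2\Big).
\]
\end{lemma}

\begin{proof}
In \eqref{free} we always have $|\widehat F|\lesssim\mathfrak a$. Let $t\geq T^{3/4}$ and $|\xi-kt|\leq T^{1/2}$. The times with $|t'-kt/l|>T^{2/3}$ contribute $O(\mathfrak aT^{-2/3})$. For the other times we freeze the first argument of $\widehat B$ at $kt/l$. This gives $\widehat F(t,\xi)=z(t)+O(\mathfrak aT^{2/3}/T_1)$. It follows that
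\[
\|f^\flat-z\,\delta_{\pi/2}\|_{L^2H^{-1}}\la T^{3/8}\mathfrak a.
\]
Next, $(\partial_t+ikJ)(-z\mathcal G_k)=-z'\mathcal G_k-ikUz\Di\delta_{\pi/2}$. By Lemma \ref{smooth}, $\|f^c+z\mathcal G_k\|_{[k]}\la T^{3/8}\mathfrak a$. Finally, $\Di(\delta_{\pi/2}-\mathcal G_k)=\mathcal G_k$.
\end{proof}

\subsection{The complex medium}
Define
\[
h^\pm=\sum_{j\le j_0}\eps_1^jA_j^\pm(0),\qquad h'=\sum_{j\le j_0}\eps_1^jW_j(0),\qquad W=2f_2[h^+,h^-]+f_1[h'].
\]
By tameness, the three directions have $\G^{\lambda,s}$ norms at most $e^{CN^s}=T^{o(1)}$.

The functions $M_*$ and $\sum\eps^jA_j^\pm$ solve their equations up to terms of level greater than $j_0$. By Proposition \ref{propS} (i), (ii), they agree with $v$ and $f_1[h^\pm]$ up to $\eps^{j_0}T^C$ and $G^d\eps^{j_0}T^C$ respectively. Here $e^{\Gamma_0T}\la1$, because $R=G$. By Lemmas \ref{early} and \ref{late}, the function $w=W-\sum\eps^jW_j-E$ has data $O(T^{-50})$ and satisfies
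\[
L_vw=e^{i(2N-m)x+imtU}B_1+\text{errors}.
\]
Its mode $N$ is that of $W$. Proposition \ref{propS} (ii) and Lemma \ref{smooth} give $\|w\|_0\la G^{2d}\eps T^{-7/2}$. By \eqref{bil}, we may then replace $L_v$ by $L_0+\{\Di\cdot,V\}$, at the cost of a source that is smaller by a factor $T^{-1/4+C\kappa}$.

Let $l_i=2N-im$. For $1\le i\leq d$ define recursively
\[
z_i(t)=\frac{2\pi}{l_{i-1}}B_i\Big(\frac{l_it}{l_{i-1}},\frac\pi2\Big),\qquad B_{i+1}=\eps m\,l_i\,t\,U'g\,z_i(t)\,\mathcal G_{l_i}.
\]
Then $z_{i+1}(t)=c_it'z_i(t')$, where $t'=l_{i+1}t/l_i$ and $|c_i|\approx\eps/N=G/T$. Therefore
\[
|z_i|+T_1|z_i'|\la(CG)^{i-1}\eps T^{-4},
\]
and $B_i$ satisfies the hypothesis of Lemma \ref{echo} with $\mathfrak a\la G^{i-1}\eps T^{-4}$. By \eqref{seed},
\begin{equation}\label{zd}
|z_d(t)|\geq(cG)^{d-1}\eps T^{-4-C\kappa}\qquad\text{for }|t-2t_*|\leq N^{-C}t_*.
\end{equation}

Let $\widetilde w=\sum_{i\le d}\widetilde w_i$, where $L_0\widetilde w_i=e^{il_ix+imtU}B_i$ with zero data. The source for $\widetilde w_{i+1}$ is exactly $-\mathcal R\widetilde w_i$, with $\Di\widetilde w_i$ replaced by $z_i\mathcal G_{l_i}e^{il_ix}$. By Lemma \ref{echo} and Proposition \ref{propS} (i), $\widetilde w$ solves the equation for $w$ on the modes $k\geq N$, up to sources that are smaller than the main one by a factor $T^{-1/8+C\kappa}$. Lower modes do not act on these modes. Proposition \ref{propS} (ii) now gives
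\[
\|\Di(W-\widetilde w)_N\|_{L^2H^1}\la G^d\eps T^{-7/2-1/8}.
\]
By \eqref{zd} and Lemma \ref{echo}, $\|\Di\widetilde w_N\|_{L^2H^1}\geq G^d\eps T^{-7/2-C\kappa}$. For small $\kappa$ we conclude that
\begin{equation}\label{onesided}
\|W_N\|_{[N]}\geq G^dT^{-5}\qquad\text{when }(\eps_1,\eps_2)=(\eps_0,0),
\end{equation}
where $W_N$ now denotes the mode $N$ of $W$.

\subsection{The real medium}\label{real}
The function $W$ is holomorphic for $|\eps_1|,|\eps_2|\leq T^\kappa\eps_0$. Proposition \ref{propS} (iii) with $R=T^\kappa G$ gives $\|W_N\|_{[N]}\leq T^4(T^\kappa G)^d$ on this polydisc. By translation invariance, $W_N$ contains only the monomials $\eps_1^{d+i}\eps_2^i$. So on the diagonal $\eps_1=\eps_2=\eps$ we can write $W_N=\eps^d\Phi(\eps)$, where
\[
\|\Phi(\eps)\|_{[N]}\leq T^4(G/\eps_0)^d\quad\text{for }|\eps|\leq T^\kappa\eps_0,\qquad\|\Phi(0)\|_{[N]}\geq T^{-5}(G/\eps_0)^d .
\]
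The second inequality is \eqref{onesided}.

On $|\eps|\leq\eps_0$, the Taylor polynomial of $\Phi$ of degree $\lceil12/\kappa\rceil$ approximates $\Phi$ within $T^{-7}(G/\eps_0)^d$. The value at $0$ of a polynomial of fixed degree is controlled by its supremum on $[\eps_0/2,\eps_0]$. Hence, for some $\eps$ in this interval,
\[
\|W_N\|_{[N]}\geq c\,2^{-d}G^dT^{-5}\geq G^dT^{-6}.
\]
Choose $G$ with $\kappa\log G\geq110m$, so that this is at least $T^{103}$.

The background is now real. Split $h^\pm$ and $h'$ into real and imaginary parts, polarize $f_2$, and normalize the Gevrey norm. This loses only a factor $T^{o(1)}$ and gives the required direction $h$. \qed

\section{Spectral theory of the linearized operator}\label{spec}

Fix $k\geq2$ and let $h_n=k^2+n^2-1$. In terms of the sine coefficients $q_n$ of $\Lambda f$, the equation $Jf=cf$ reads
\begin{equation}\label{rec}
q_{n+1}+q_{n-1}=2c(1+h_n^{-1})q_n,\qquad q_0=0.
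\end{equation}
Let $q_n(c)$ be the polynomial solution with $q_1=1$, and let $e(c)=\Lambda^{-1}\sum q_n(c)\sin ny$. The spectral theorem gives
\[
f=\int\widehat f(c)\,e(c)\,d\mu(c),\qquad\widehat f(c)=\sum_nf_nq_n(c).
\]
The matrix of $\Lambda(J-z)^{-1}$ is $\mathsf G(n,n';z)=\int q_nq_{n'}(c-z)^{-1}d\mu$.

For $c=\cos p\in(-1,1)$, let $\mathsf j_n\sim e^{inp}$ be the Jost solution of the recurrence, and let $F=\mathsf j_0$. We use the following standard facts for summable perturbations of the free Jacobi matrix \cite{Tes}. The measure $\mu$ is absolutely continuous on $(-1,1)$, and
\begin{equation}\label{jost}
\mu'=\frac{2\sin p}{\pi|F|^2},\qquad F=q_{n+1}\mathsf j_n-q_n\mathsf j_{n+1},\qquad q_n=\frac{\overline F\mathsf j_n-F\overline{\mathsf j_n}}{2i\sin p}.
\end{equation}
For $n\leq n'$, the boundary values of $\mathsf G$ are $-2q_n\mathsf j_{n'}/F$ and its conjugate.

\begin{lemma}\label{jacobi}
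The measure $\mu$ is absolutely continuous and supported in $[-1,1]$. Uniformly in $k$,
\[
\mu'\approx\frac{\sin p}{(1+(k\sin p)^{-1})^{2}},\qquad|\partial_c^j\mu'|\lesssim_jk^2(1-c^2)^{3/2-j},\qquad|q_n(c)|\lesssim n^2,
\]
and $|\mathsf G(n,n';z)|\lesssim\min(n,n')$ for all $z\notin[-1,1]$.
\end{lemma}

\begin{proof}
By symmetry we assume $p\in(0,\pi/2]$. Let $n_1=\max(1,\lfloor c_0/p\rfloor)$ with $c_0$ small.

{\bf Step 1: $n\leq n_1$.} At $c=1$ the sequence $h_n$ solves the recurrence. Hence
\begin{equation}\label{q0}
q_n^0:=q_n(1)=h_0h_n\Sigma_n\approx n(1+n/k),\qquad\Sigma_n=\sum_{0\le i<n}\frac1{h_ih_{i+1}}.
\end{equation}
So $\pm1$ are not eigenvalues. The sequence $q^0_n$ is convex, so $q_n^0/n$ increases.

The Volterra kernel of the recurrence at $c=1$ is $h_nh_i(\Sigma_n-\Sigma_i)$, and it is $\lesssim i\,q_n^0/q_i^0$. Iteration gives $|q_n/q_n^0-1|\leq1/2$ for $n\leq n_1$, even for complex parameters within $p/10$ of $p$. Summing the recurrence then gives $|q_{n+1}-q_n|\lesssim q_n^0/n$.

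{\bf Step 2: $n\geq n_1$.} Write $h_n^{-1}=\int_0^\infty e^{-n\tau}w(\tau)\,d\tau$ with $w=k_\flat^{-1}\sin k_\flat\tau$. Then
\[
\mathsf j_n=e^{inp}\Big(1+\int_0^\infty e^{-n\tau}\rho(\tau)\,d\tau\Big),\qquad\rho=\frac{c\,(w+w*\rho)}{\cos(p+i\tau)-c}.
\]
We have $|w|\leq\tau$. The denominator is $\gtrsim\tau(p+\tau)$ for $\tau\leq1$ and $\gtrsim e^\tau$ for $\tau\geq1$, also in the complex disc. Gronwall's inequality gives $|\rho|\lesssim p^{-1}(1+\tau/p)^C$. Thus $|\mathsf j_n|\lesssim1$ for real $p$ and $n\geq n_1$. In the disc, $|\mathsf j_{n_1}|\lesssim1$ and $|\mathsf j_{n_1+1}-\mathsf j_{n_1}|\lesssim p$.

{\bf Step 3.} The second identity in \eqref{jost}, at $n=n_1$, gives $|F|\lesssim pq^0_{n_1}\approx1+(kp)^{-1}$ in the disc. The third gives the reverse inequality for real $p$. This proves the estimate for $\mu'$, and Cauchy's inequalities bound its derivatives. The third identity also gives $|q_n|\lesssim|F|/p\lesssim n^2$ for $n\geq n_1$.

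Let $n\leq n'$. If $n'\geq n_1$, these bounds give $|q_n\mathsf j_{n'}/F|\lesssim n$. If $n'<n_1$, use
\[
\frac{\mathsf j_{n'}}{q_{n'}}=\frac{\mathsf j_{n_1}}{q_{n_1}}+F\sum_{n'\leq i<n_1}\frac1{q_iq_{i+1}}
\]
and the monotonicity of $q_i^0/i$ to reach the same bound. The density $q_nq_{n'}\mu'$ is H\"older continuous on $\R$, so the maximum principle extends the bound to all $z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth} for $W=0$]
By Lemma \ref{jacobi}, the resolvent of $J$, multiplied on both sides by $(k^2+n^2)^{-1/2}$, has matrix $O(1/\max(n,n'))$. By Hardy's inequality it is bounded on $\ell^2$, uniformly in $z$ and $k$. Kato's smoothing theorem \cite{Kato} gives
\[
\|\Di e^{-iktJ}f\|_{L^2H^1_k}\lesssim|k|^{-1/2}\|f\|_{L^2}.
\]
This handles $f(0)$ and $S_1$, and by duality the $L^\infty L^2$ bound for $S_2$. Plancherel's theorem in time gives $\|\Di f\|_{L^2H^1_k}\lesssim|k|^{-1}\|S_2\|_{L^2H^1_k}$.
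\end{proof}

\begin{proof}[Proof of Lemma \ref{thr}]
(i) Markov's inequality gives $|\partial_c^jq_n|\lesssim n^{2j+2}$. So $\widehat h$ is smooth, and $e(c)$ is $C^j$ in $c$ with values in $H^{-2j-3}$. For $c\geq9/10$, the equation $(U-c)e+U\Di e=0$ shows that $e(c)$ is smooth in $(c,y)$ on $\{U\leq4/5\}$, with bounds polynomial in $k$. In the integral
\[
\int e^{-ikt(c-1)}\widehat h(c)e(c)\mu'(c)\,dc,
\]
decompose dyadically in $1-c$ and integrate by parts, using Lemma \ref{jacobi}. This gives (i).

(ii) Here $\widehat h=\chi$. Replacing $e(c)$ by $e(1)$ leaves a symbol of order $-7/2$, and $a(t)=\int e^{-ikt(c-1)}\chi\,d\mu$. By \eqref{q0}, $\alpha=\Di e(1)$ has sine coefficients $-h_0\Sigma_n$. These are bounded by $\gamma_k:=h_0\Sigma_\infty\approx k^{-1}$. Summation by parts shows that $2\sin(y/2)\alpha(y)\to-\gamma_k$ as $y\to0^+$. On $(0,\pi]$ we have
\[
\alpha''=\Big(k_\flat^2+\frac1{2\sin^2(y/2)}\Big)\alpha,\qquad\alpha(\pi)=0.
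\]
The solutions of this equation are $(\partial_y-\frac12\cot\frac y2)u$ with $u''=k_\flat^2u$, which gives \eqref{alpha}.

(iii) The function $\phi(x)=(\chi\mu')(1-x)$ satisfies $\phi(0)=\phi'(0)=0$ and $\phi(x)\gtrsim x^{3/2}$ for small $x>0$. Fourier inversion gives
\[
x^{3/2}\lesssim N\int|a(t)|\min\big(|Ntx|^2,|Ntx|\big)\,dt.
\]
Take $x=e^{-N/\kappa}$. Since $|a|\le N^C\langle t\rangle^{-5/2}$, the times with $|tx|\notin[N^{-C'},N^{C'}]$ can be discarded if $C'$ is large. So $|a(t_*)|\geq N^{-C''}t_*^{-5/2}$ for some $t_*>0$ in this range. The bound $|a'|\leq N^C\langle t\rangle^{-7/2}$ extends this to an interval.
\end{proof}

\end{document}
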